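\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newcommand\R{\mathbb R}
\newcommand\Sp{\mathbb S}
\newcommand\e{\varepsilon}
\newcommand\dO{\partial\Omega}
\newcommand\jp[1]{\langle #1\rangle}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cM{\mathcal M}
\newcommand\cE{\mathcal E}
\newcommand\cI{\mathcal I}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Sharp dispersion outside strictly convex obstacles]{Sharp $L^{p'}\to L^p$ dispersion for the wave and Schr\"odinger equations outside strictly convex obstacles}
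\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet wave and Schr\"odinger flows outside an arbitrary smooth strictly convex obstacle in $\R^d$, $d\ge3$. Both obey the Euclidean $L^{p'}\to L^p$ dispersive estimates, at all times and frequencies, for $2\le p\le 2(d-1)/(d-3)$, endpoint included. For larger $p$ they lose at most $\frac{d-3}3-\frac{2(d-1)}{3p}$ derivatives. Outside a ball, both the range and the loss are optimal. We also show that outside a generic strictly convex obstacle in $\R^4$ there is no loss for any $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Theta\subset\R^d$, $d\ge3$, be a \emph{strictly convex obstacle}: a compact convex body whose boundary is smooth and has positive definite second fundamental form. Let $\Omega=\R^d\setminus\Theta$ and let $H=-\Delta_\Omega$ be the Dirichlet Laplacian. We are concerned with the equations
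\[
(\partial_t^2+H)u=0,\qquad (i\partial_t-H)v=0\qquad\text{in }\R\times\Omega .
\]
Fix $\chi\in C_0^\infty((\frac12,2))$. For a frequency $\lambda>0$ and $2\le p\le\infty$ we write
\[
W_\lambda(t)=\chi(\sqrt H/\lambda)e^{-it\sqrt H},\qquad S_\lambda(t)=\chi(\sqrt H/\lambda)e^{-itH},\qquad n=d-1,\qquad \delta=\tfrac12-\tfrac1p .
\]
In $\R^d$ the kernels of these operators are bounded, respectively, by multiples of
\[
\cM_W=\lambda^d\jp{\lambda t}^{-n/2},\qquad \cM_S=|t|^{-d/2},
\]
where $\jp s=(1+s^2)^{1/2}$. Their $L^{p'}\to L^p$ norms are therefore $O(\cM_W^{2\delta})$ and $O(\cM_S^{2\delta})$.

Outside a strictly convex obstacle, lossless Strichartz estimates are due to Smith and Sogge \cite{SS} for waves and to Ivanovici \cite{Iv10} for Schr\"odinger; neither proof goes through dispersion. Dispersion for radial data outside a ball was obtained in \cite{LSZ}. Ivanovici and Lebeau \cite{IL} announced the Euclidean $L^1\to L^\infty$ bounds for strictly convex obstacles in $\R^3$. Ivanovici \cite{Iv} proved them for the ball, and the cylinder is treated in \cite{II}. It is also shown in \cite{IL,Iv} that for a ball and $d\ge4$ these bounds fail by a factor $\lambda^{(d-3)/3}$ at the Poisson--Arago spot. Losses due to focusing on conic manifolds are studied in \cite{JZ}.

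For $d\ge4$, interpolation from $p=\infty$ must therefore lose derivatives for every $p>2$. Our main result shows that there is in fact no loss up to a critical exponent. Set
\[
p_d=\frac{2(d-1)}{d-3}\quad(p_3=\infty),\qquad \gamma=\gamma(p)=\frac23(n\delta-1)_+=\Big(\frac{d-3}3-\frac{2(d-1)}{3p}\Big)_+ ,
\]
so that $\gamma=0$ exactly when $p\le p_d$.

\begin{thm}\label{main}
Let $\Theta\subset\R^d$, $d\ge3$, be a strictly convex obstacle, $2\le p\le\infty$ and $N\ge0$. For all $\lambda>0$ and $t\ne0$,
\begin{align}
\|W_\lambda(t)\|_{L^{p'}(\Omega)\to L^p(\Omega)}&\lesssim \cM_W^{2\delta}\big(1+\lambda^\gamma\min\{1,|t|\lambda^{-1/3}\}^N\big),\label{mainW}\\
\|S_\lambda(t)\|_{L^{p'}(\Omega)\to L^p(\Omega)}&\lesssim \cM_S^{2\delta}\big(1+\lambda^\gamma\min\{1,|t|\lambda^{2/3}\}^N\big).\label{mainS}
\end{align}
Moreover, without frequency cut-off,
\begin{equation}\label{mainfull}
\|e^{-itH}\|_{L^{p'}(\Omega)\to L^p(\Omega)}\lesssim|t|^{-d(\frac12-\frac1p)}\qquad\text{for }2\le p\le p_d .
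\end{equation}
\end{thm}

Implicit constants never depend on $\lambda$, $t$, or the points at which kernels are evaluated.

\begin{rmq}
The case $d=3$, $p=\infty$ contains \cite[Theorem 1.1]{Iv} and the statement announced in \cite{IL}. For $d\ge4$ we have not found in the literature a global lossless estimate for non-radial data for any $p>2$, even outside a ball. The exponent $p_d$ is that of the endpoint Strichartz estimate for waves, and it exceeds the Sobolev exponent $2d/(d-2)$.
\end{rmq}

The exponents can be understood as follows. At distance $r$ from the obstacle, put $\Lambda=\lambda/r$. The apparent contour radiates a diffracted wave of relative strength $\Lambda^{-1}$. A restriction estimate for the contour shows that focusing amplifies the $L^{p'}\to L^p$ norm by at most $\Lambda^{n\delta}$. For $r\ll\lambda^{1/3}$, rays must creep along the boundary in order to focus, and they are damped. The worst case is thus $\Lambda=\lambda^{2/3}$, where $\Lambda^{n\delta-1}=\lambda^\gamma$ for $p\ge p_d$. The ball realizes it.

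\begin{thm}\label{sharp}
Let $d\ge4$, let $\Theta$ be the unit ball, $p_d<p\le\infty$, $\chi\ge0$ and $\chi(1)>0$. There is $C$ such that, for $\lambda\ge C$,
\[
\|W_\lambda(t)\|_{L^{p'}\to L^p}\gtrsim\lambda^\gamma\cM_W^{2\delta}\quad(t\ge C\lambda^{1/3}),\qquad
\|S_\lambda(t)\|_{L^{p'}\to L^p}\gtrsim\lambda^\gamma\cM_S^{2\delta}\quad(t\ge C\lambda^{-2/3}).
\]
In particular, $e^{-itH}$ is unbounded from $L^{p'}$ to $L^p$ for every $t\neq0$.
\end{thm}

A remark in the introduction of \cite{Iv} predicts losses for generic obstacles in higher dimensions. In dimension four they do not occur.

\begin{thm}\label{generic}
For a $C^\infty$-open and dense set of strictly convex obstacles in $\R^4$, one has $\|W_\lambda(t)\|_{L^1\to L^\infty}\lesssim\cM_W$ and $\|e^{-itH}\|_{L^1\to L^\infty}\lesssim|t|^{-2}$ for all $\lambda>0$ and $t\neq0$.
\end{thm}

For other obstacles and $p>p_d$ we do not determine the exact loss.

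Section \ref{s2} derives the representations of the Green function that we need. As in \cite{IL,Iv}, they rest on the Melrose--Taylor parametrix and Kirchhoff's formula. Section \ref{s3} isolates one explicit term, the Poisson term, and proves the Euclidean pointwise bounds for everything else. In Section \ref{s4} we estimate the Poisson term with Stein's oscillatory integral theorem and prove Theorem \ref{main}. Theorems \ref{sharp} and \ref{generic} are proved in Section \ref{s5}. The Appendix collects facts on Airy functions and three elementary lemmas.

\section{Parametrices for the Green function in the high-frequency case}\label{s2}

We place the origin in the interior of $\Theta$ and let $\nu$ be the unit normal pointing into $\Omega$. Let $G(k,x,y)=G(k,y,x)$ be the kernel of $(H-(k+i0)^2)^{-1}$, so that
\begin{equation}\label{stone}
f(\sqrt H)(x,y)=\frac2\pi\int_0^\infty f(k)\,k\,\Im G(k,x,y)\,dk .
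\end{equation}
The free kernel is $G_0=k^{n/2-1}|x-y|^{-n/2}e^{ik|x-y|}g_0(k|x-y|)$, where $g_0(s)$ is a smooth nonvanishing function of $1/s\ge0$. Let $\cP_\pm$ be the outgoing and incoming solution operators of the exterior Dirichlet problem for $\Delta+k^2$. Let $\cS_+,\cS_-$ be the single layer potentials with kernels $G_0,\overline{G_0}$. By uniqueness and Green's formula, $G^s=G_0-G$ satisfies
\begin{equation}\label{green}
G^s(k,x,y)=(\cP_+\cS_-^*)(x,y)=\int_{\dO}G_0(k,x,z)\,\partial_\nu G(k,z,y)\,d\sigma(z).
\end{equation}

For $\psi\in C_0^\infty(\R^d)$ we have
\begin{equation}\label{res}
\|(k\partial_k)^j\psi(H-(k+i0)^2)^{-1}\psi\|_{L^2\to L^2}\le C_j\jp k^j,\qquad k>0 .
\end{equation}
Indeed, since $\Theta$ is non-trapping, the cut-off resolvent is holomorphic and bounded in a strip around $[1,\infty)$ and in a sector around $(0,1]$; see \cite{Va,Bu}.

In the rest of this section $\lambda$ is large and $k\in[\lambda/2,2\lambda]$. Pseudodifferential and Fourier integral operators are semiclassical, with parameter $1/k$. A \emph{symbol} is a function that stays bounded under $k\partial_k$ and derivatives in the other variables. \emph{Negligible} means $O(k^{-\infty})$ with all derivatives, including those in $k$. By \eqref{res} and elliptic regularity, negligible compactly supported errors in the equation or in the boundary data produce locally negligible errors in the solution. Parametrix identities are understood modulo such errors. Near $\dO$ we use normal coordinates $(x',x_d)$, with $x_d>0$ in $\Omega$.

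\subsection{The elliptic and transverse parts}
Let $Q$ be a pseudodifferential operator of order $0$ on $\dO$. We use three classical facts; see \cite{MT,SV,Ga}.

\begin{enumerate}
\item[(F1)] If $Q$ is microsupported in $\{|\xi|\ge1+\e\}$, the kernels of $(\cP_+-\cP_-)Q$ and $(\cS_+-\cS_-)Q$ are negligible.
\item[(F2)] If $Q$ is microsupported near $(\bar z,\bar\xi)$ with $|\bar\xi|<1$, geometrical optics applies. For $x$ near $\bar z$, the kernels of $\cP_\pm Q$ and $k\cS_\pm Q$ have the form $k^n\int e^{ik(\varphi_\pm(x,\xi)-z\cdot\xi)}a\,d\xi$. Here $a$ is a symbol and $\varphi_\pm=x'\cdot\xi\pm x_d(1-|\xi|_{x'}^2)^{1/2}+O(x_d^2)$.
\item[(F3)] The kernel of $\cP_\pm$ is negligible near any pair of distinct boundary points. This reflects the fact that rays leaving $\Theta$ never return.
\end{enumerate}

\subsection{The glancing part}
Write $\eta=(w,\eta')\in\R\times\R^{n-1}$. For $A\in\{\Ai,A_+,A_-\}$ (see Section \ref{airy}) put $A^0=A(-k^{2/3}w)$. The following is the Melrose--Taylor parametrix \cite{MT85,MT}; see also \cite{Zw,SS} and, in semiclassical form, the appendices of \cite{SV,Ga}.

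\begin{prop}\label{MTp}
Let $\bar z\in\dO$ and let $\bar\xi$ be a unit tangent vector at $\bar z$. Near $(\bar z,0)\in\R^d\times\R^n$ there are real smooth functions $\theta,\zeta$ and classical symbols $a,b$ with the following properties.
\begin{enumerate}
\item $\theta(\bar z,\eta)=0$, $\nabla\theta(\bar z,0)=\bar\xi$, and $\eta\mapsto\nabla_{x'}\theta$ is a local diffeomorphism. Also $\zeta=-w-x_d\,e(x,\eta)$ with $e>0$, $a$ is elliptic, and $b=0$ on $\dO$.
\item The equations $|\nabla\theta|^2-\zeta|\nabla\zeta|^2=1$ and $\nabla\theta\cdot\nabla\zeta=0$, and the transport equations, hold in $\{\zeta\le0\}$ and to infinite order on $\dO$. Thus
\[
E[A]=e^{ik\theta}\big(aA(k^{2/3}\zeta)+k^{-1/3}bA'(k^{2/3}\zeta)\big)
\]
is mapped by $k^{-2}\Delta+1$ to an expression of the same form whose coefficients are, with their derivatives, $O(k^{-N}+\min\{\zeta_+,|x_d|\}^N)$ for all $N$.
\item Let $Jg=\int e^{ik\theta}a\,g\,d\eta\,|_{\dO}$. If $g$ is polynomially bounded and microlocalized close enough to $(0,0)\in T^*\R^n$, then in a fixed neighborhood of $\bar z$
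\begin{equation}\label{poisson}
\cP_\pm Jg=\int E[A_\pm]\,\frac{g}{A_\pm^0}\,d\eta .
\end{equation}
\end{enumerate}
\end{prop}

On $\dO$ the second eikonal equation gives $\partial_\nu\theta=0$. Hence
\begin{equation}\label{normal}
\partial_\nu E[A]=e^{ik\theta}\big((\partial_\nu a)A^0+k^{2/3}a_1(A')^0\big)\quad\text{on }\dO,
\end{equation}
with $a_1=a\partial_\nu\zeta+k^{-1}\partial_\nu b$ elliptic. We define $J_1$ like $J$, with $a_1$ in place of $a$.

We now extract the oscillations of the Airy factors. Let $\phi(w)=\frac23w^{3/2}\psi_0(\lambda^{2/3}w)$, where $\psi_0$ is smooth, vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. For $x,y\in\overline\Omega$ set
\[
X=x_d\,e(x,\eta),\quad Y=y_d\,e(y,\eta),\quad \mu=(|w|+\lambda^{-2/3})^{1/2},\quad \mu_x=\mu+\sqrt{x_d},\quad\mu_y=\mu+\sqrt{y_d}.
\]
Let $\cE_s=1$ for $w\ge0$ and $\cE_s=\jp{\lambda\mu\min\{s,\mu^2\}}^{-1}$ for $w<0$. We write $c\in S(B)$ if $c$ remains $O(B)$ under repeated application of $k\partial_k$, $\mu^2\partial_w$ and derivatives in the other integration variables.

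\begin{lemma}\label{airyfac}
For every $N$,
\begin{align*}
E[A_+]/A_+^0&\in e^{ik(\theta+\phi(w+X)-\phi(w))}\,S\big((\mu/\mu_x)^{1/2}\cE_{x_d}^N\big),\\
\Ai^0&\in\textstyle\sum_\pm e^{\pm ik\phi(w)}S(\lambda^{-1/6}\mu^{-1/2}\cE_1^N),\\
\Ai^0A_+^0&\in\textstyle\sum_\pm e^{ik(\phi(w)\pm\phi(w))}S(\lambda^{-1/3}\mu^{-1}).
\end{align*}
\end{lemma}

\begin{proof}
Everything is immediate from Section \ref{airy}, except the first line for $w\ll-\lambda^{-2/3}$. If $X\le|w|/2$, the quotient is $e^{ik\theta}$ times an element of $S(1)$ times $\exp(-\frac23k(|w|^{3/2}-|w+X|^{3/2}))$. The exponent lies in $S(\lambda\mu x_d)$ and is comparable to $-\lambda\mu x_d$, which gives the claim. If $X\ge|w|/2$, there is a factor $O(e^{-c\lambda\mu^3})$. It absorbs all powers of $\mu_x^2/(|w+X|+\lambda^{-2/3})\lesssim\lambda^{2/3}\mu^2$.
\end{proof}

\subsection{A source close to the boundary}

\begin{prop}\label{near}
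Let $Q$ be microsupported close to $(\bar z,\bar\xi)$, where $|\bar\xi|=1$. For $x,y\in\overline\Omega$ near $\bar z$ and $D=\max\{x_d,y_d\}$, the kernel $k^{1-n}(\cP_+Q\cS_-^*)(x,y)$ is the sum over $\iota\in\{0,1\}$ of integrals $\int e^{ik\Psi}c\,d\eta$, where
\[
\Psi=\theta(x,\eta)-\theta(y,\eta)+\phi(w+X)+\phi(w+Y)-2\iota\phi(w),\qquad c\in\textstyle\bigcap_NS\big((\mu_x\mu_y)^{-1/2}\cE_D^N\big).
\]
The support of $c$ shrinks to $\eta=0$ with the microsupport of $Q$.
\end{prop}

\begin{proof}
We first show that, for $g$ as in \eqref{poisson} and a constant $c_0\ne0$,
\begin{equation}\label{single}
\cS_-J_1g=c_0k^{-2/3}\int E[A_-]\Ai^0g\,d\eta\quad\text{in $\overline\Omega$ near }\bar z ;
\end{equation}
compare \cite[Section 4.5]{Ga}. Inside $\Theta$ let $u=\int E[\Ai]A_-^0g\,d\eta$. Up to powers of $k$, the Airy factors here are $O(\exp(-ck\min\{\zeta_+,|x_d|\}^{3/2}))$, so $(\Delta+k^2)u$ is negligible. Also $u$ is negligible away from $\bar z$: by this bound if $|x_d|$ is not small, and otherwise by non-stationary phase in $\eta$, the frequencies of $g$ and of the Airy factors being small. So $u$ extends to all of $\Theta$.

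Extend $u$ to $\Omega$ by $\cP_-(u|_{\dO})=\cP_-J(\Ai^0A_-^0g)$. By \eqref{poisson} this is the integral in \eqref{single}. By \eqref{normal} and the constancy of the Wronskian, $\partial_\nu u$ jumps across $\dO$ by a nonzero constant times $k^{2/3}J_1g$. Since $u$ is continuous and incoming, \eqref{single} follows.

The operators $k^{n/2}J$ and $k^{n/2}J_1$ are elliptic and quantize the same canonical transformation. Hence $Q=k^nJBJ_1^*$, with $B$ pseudodifferential and microsupported near $(0,0)$. We obtain
\[
(\cP_+Q\cS_-^*)(x,y)=\bar c_0k^{n-2/3}\int\frac{E[A_+](x,\eta)}{A_+^0}\;B\Big(\Ai^0A_+^0\,\frac{\overline{E[A_-](y,\cdot)}}{A_+^0}\Big)(\eta)\,d\eta .
\]
Lemma \ref{airyfac} applies to $\overline{E[A_-]}$ with $-\theta$ in place of $\theta$. So the argument of $B$ is a sum of two terms $e^{ik\varphi}c$, with $\varphi=-\theta+\phi(w+Y)\pm\phi(w)$ and $c\in S(\lambda^{-1/3}(\mu\mu_y)^{-1/2}\cE_{y_d}^N)$.

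It remains to see that $B$ preserves this form. We have $Bf(\eta)=\int\check b(k,\eta,s)f(\eta+s/k)\,ds$, where $\check b$ is a symbol which is Schwartz in $s$. We may restrict to $|s|\le\lambda^{1/6}$, and then the shift leaves the weights comparable. The shift produces the factor $\exp(is\cdot\int_0^1\nabla\varphi(\eta+\tau s/k)\,d\tau)$. This lies in $S(1)$ up to powers of $\jp s$ and, where $-w\sim Y$, up to powers of $\lambda\mu^3$. These are absorbed by $\check b$ and $\cE_{y_d}^N$.
\end{proof}

\subsection{A source away from the boundary}
Fix $c_1>0$ and let $\dist(y,\Theta)\ge c_1$. Smoothness in $y$ is understood with respect to $(1/|y|,\hat y)$, where $\hat y=y/|y|$; these parameters range over a compact set. For $z\in\dO$ put
\[
Z=\nu(z)\cdot\frac{y-z}{|y-z|}.
\]
The apparent contour is $\{Z=0\}$, and $d_zZ\ne0$ there by strict convexity. Part (2) below is the corrected Kirchhoff approximation of Melrose and Taylor \cite{MT85}, for a point source; we follow their derivation.

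\begin{prop}\label{far}
(1) For $x$ in a thin enough neighborhood of $\dO$, $k^{1-n/2}|y|^{n/2}e^{-ik|y|}G^s$ is a finite sum of terms $e^{ik\varphi}a$, with $\varphi$ bounded and $a$ a symbol, and of integrals
\begin{equation}\label{farint}
k^{n+1/2}\int_{\R\times\R^{2n}}e^{ik(\Gamma(x,y,w,u)+\phi(w+X)-2\iota\phi(w))}c\,dw\,du,\qquad c\in\textstyle\bigcap_NS(\mu_x^{-1/2}\cE_1^N),\quad\iota\in\{0,1\}.
\end{equation}
Here $\eta'$ is part of $u$ and $\Gamma$ is smooth. The amplitude $c$ may be taken supported arbitrarily close to a point where $w=x_d=0$, $\nabla_u\Gamma=0$ and $\det\nabla_u^2\Gamma\ne0$.

(2) We have $\partial_\nu G(k,z,y)=k\,G_0(k,z,y)\,\beta(k,Z,z,y)$, where $\beta=-2iZ_++O(k^{-1/3})$ and
\begin{equation}\label{beta}
|(k\partial_k)^l\partial_Z^j\partial_{z,y}^\alpha\beta|\lesssim(k^{-1/3}+|Z|)^{1-j}\jp{k^{1/3}Z_-}^{-N}\quad\text{for all }l,j,\alpha,N .
\end{equation}
\end{prop}

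\begin{proof}
Near $\Theta$, $k^{1-n/2}|y|^{n/2}e^{-ik|y|}G_0$ is a WKB solution with phase $\varphi_y=|x-y|-|y|$. Locally in $y$, split it into WKB solutions $u^i$ carried by thin tubes of rays. Tubes that miss $\Theta$ contribute nothing. For a transverse tube, $\cP_+u^i$ is the reflected WKB wave near the entry point and equals $u^i$ near the exit point. So $\partial_\nu(u^i-\cP_+u^i)$ is $ke^{ik\varphi_y}$ times a symbol, with leading term $-2ikZ_+u^i$, and it is negligible where $Z<0$.

Consider a tube around a ray tangent at $(\bar z,\bar\xi)$. By (F3) we need only work near $\bar z$. Let
\[
\mathcal Tg=k^{n/2+1/6}\int E[\Ai]\,g\,d\eta=\frac{k^{(n+1)/2}}{2\pi}\iint e^{ik(\theta+\sigma\zeta+\sigma^3/3)}(a+i\sigma b)\,g\,d\sigma\,d\eta .
\]
At $(\bar z,0)$ the vectors $\partial_{\eta'}\nabla\theta$ and $\nabla\zeta$ form a basis of $\bar\xi^\perp$. Hence $\mathcal T$, followed by restriction to $\Pi=\bar z+\bar\xi^\perp$, is an elliptic Fourier integral operator associated with a canonical transformation. Let $F$ be its inverse applied to $u^i|_\Pi$. Then $\mathcal TF$ and $u^i$ solve the Helmholtz equation, have frequencies near $\bar\xi$ and agree on $\Pi$. So they agree near $\bar z$. Writing out the inverse, with $u=(\eta',\tilde\sigma,\tilde x)$, $\tilde x\in\Pi$, and a symbol $f$, we get
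\begin{gather*}
u^i=k^{n+1}\int e^{ik(\Gamma+\sigma\zeta+\sigma^3/3)}(a+i\sigma b)f\,d\sigma\,dw\,du,\\
\Gamma=\theta(x,\eta)+\varphi_y(\tilde x)-\theta(\tilde x,\eta)-\tilde\sigma\zeta(\tilde x,\eta)-\tilde\sigma^3/3 .
\end{gather*}
At the base point, the $(\eta',\tilde\sigma)$ block of $\nabla_u^2\Gamma$ vanishes and the mixed block with $\tilde x$ is invertible. Thus $\det\nabla_u^2\Gamma\ne0$. By \eqref{poisson},
\[
\cP_+u^i=k^{n/2+1/6}\int E[A_+]\frac{\Ai^0}{A_+^0}F\,d\eta,
\]
and Lemma \ref{airyfac} gives (1).

Next, \eqref{normal}, the Wronskian relation and \eqref{fock} give
\[
\partial_\nu(u^i-\cP_+u^i)=Ck^{n+2}\int e^{ik(\Gamma-\sigma w+\sigma^3/3)}\,k^{-1/3}\mathsf F(k^{1/3}\sigma)\,a_1f\,d\sigma\,dw\,du .
\]
This is the phase of $u^i|_{\dO}$. Its Hessian in $(\sigma,w,u)$ at the base point has determinant $-\det\nabla_u^2\Gamma\neq0$, and its critical value is $\varphi_y$. Differentiating the critical value in the normal direction gives $-Z=\sigma_c\partial_\nu\zeta$, that is, $\sigma_c=Z/e$.

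Each derivative of the amplitude costs at most $k^{1/3}$, so stationary phase applies. After division by $ke^{ik\varphi_y}$, the $j$th term is
\[
\sum_{l\le2j}k^{-j+(l-1)/3}\,\mathsf F^{(l)}(k^{1/3}\sigma_c)\,b_{jl},
\]
with classical symbols $b_{jl}$, and the remainders have arbitrarily high order. This proves \eqref{beta}. It also gives $\beta=b_0(z,y)Z_++O(k^{-1/3})$. The transverse case, at fixed $Z>0$, identifies $b_0=-2i$.
\end{proof}

\section{Pointwise bounds away from the Poisson term}\label{s3}

We use one norm for both equations. For a function $F$ on $[\lambda/2,2\lambda]$ and $L\ge0$, set
\[
\|F\|_L=\inf\Big\{\int\Big(1+\frac{|\tau|}{\jp{\lambda L}}\Big)^d|f(\tau)|\,d\tau:\ F(k)=\int e^{ik\tau/\lambda}f(\tau)\,d\tau\Big\}.
\]
This norm is submultiplicative and invariant under conjugation. If $|(k\partial_k)^jb|\le B$ for $j\le d+2$, then
\begin{equation}\label{trivial}
\|e^{ikT}b\|_L\lesssim B\,\big(1+\lambda|T|/\jp{\lambda L}\big)^d .
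\end{equation}

\begin{dfn}
A kernel $K(k,x,y)$ is \emph{dispersive} if $k^{1-n}K$ is a sum of boundedly many terms, each satisfying $\|F\|_L\lesssim\jp{\lambda L}^{-n/2}$ for some length $L(x,y)$ independent of $\lambda$.
\end{dfn}

For instance, $\Im G_0=c_dk^{n-1}\int_{\Sp^n}e^{ik(x-y)\cdot\omega}d\omega$ is dispersive with $L=|x-y|$, by \eqref{morse}.

\begin{lemma}\label{disp}
If $K$ is dispersive, then $\int e^{-itk}\chi(k/\lambda)kK\,dk=O(\cM_W)$ and $\int e^{-itk^2}\chi(k/\lambda)kK\,dk=O(\cM_S)$. The second bound survives summation over dyadic $\lambda$.
\end{lemma}

\begin{proof}
The first integral is bounded by $\lambda^d\int\jp{\tau-\lambda t}^{-d}|f(\tau)|\,d\tau$, hence by
\[
\lambda^d\jp{\lambda L}^{-n/2}(1+\lambda|t|/\jp{\lambda L})^{-d}\lesssim\cM_W .
\]
For the second, put $s=\lambda^2|t|$. If $s\le1$, use the bound $\lambda^d=s^{d/2}\cM_S$. If $s\ge1$, the integral $\int e^{i(\kappa\tau\mp s\kappa^2)}\kappa^n\chi(\kappa)\,d\kappa$ is $O(s^{-1/2})$ for $|\tau|\sim s$ and $O(s^{-N})$ otherwise. With $\varsigma=s/\jp{\lambda L}$ this gives
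\[
\cM_S\big(\varsigma^{n/2}(1+\varsigma)^{-d}+s^{-1}\big).
\]
Both $s$ and $\varsigma$ at least double when $\lambda$ doubles, so these bounds are summable.
\end{proof}

\begin{prop}\label{structure}
Let $\lambda_0$ be large. Let $G^P$ be the Poisson term \eqref{GP} if $\lambda\ge\lambda_0$, and $G^P=0$ otherwise. Then $\Im(G+G^P)$ is dispersive on $\Omega\times\Omega$.
\end{prop}

The proof occupies the rest of this section. We choose $c_1$ in the first case below and $c_2\le c_1$ in the second. By the symmetry of $G$, the three high-frequency cases cover all pairs $(x,y)$.

\subsection{The case $\dist(x,\Theta),\dist(y,\Theta)\le c_1$}
By compactness it suffices to work near a pair $(\bar x,\bar y)$ of boundary points. If $\bar x\ne\bar y$, then near $\bar x$ the function $G_0(k,\cdot,y)$ is a WKB wave leaving $\Theta$ transversally. By (F2) and (F3) it coincides there with $G^s$, so $G=O(k^{-\infty})$ with its $k$-derivatives.

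Let $\bar x=\bar y=\bar z$, and insert a microlocal partition of unity in $\cP_+\cS_-^*$. Pieces based away from $\bar z$ contribute $O(k^{-\infty})$ by (F3). For the elliptic piece take a real function $Q$ of $-k^{-2}\Delta_{\dO}$. Then
\[
2i\Im(\cP_+Q\cS_-^*)=(\cP_+-\cP_-)Q\cS_-^*+\cP_-Q(\cS_--\cS_+)^*,
\]
which is $O(k^{-\infty})$ by (F1). Here we use that $G_0(k,\cdot,y)$ and its $k$-derivatives are polynomially bounded in $L^1(\dO)$.

By (F2), a hyperbolic piece contributes $k^{n-1}\int e^{ik(\varphi_+(x,\xi)-\varphi_-(y,\xi))}a\,d\xi$. Put $L=|x'-y'|+x_d+y_d$. The phase divided by $L$ is $C^\infty$-close to a linear function of $(\xi,\sqrt{1-|\xi|^2})$ whose norm is comparable to $1$. So \eqref{morse} applies and this piece is dispersive.

There remain the integrals of Proposition \ref{near}. With $\ell=|x'-y'|$, we shall prove
\begin{equation}\label{goalnear}
\Big\|\int e^{ik\Psi}c\,d\eta\Big\|_\ell\lesssim\jp{\lambda\ell}^{-n/2}.
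\end{equation}
Write $\Psi=\ell\psi+\Psi_1$, where $\ell\psi=\theta(x',0,\eta)-\theta(y',0,\eta)$. Since $\partial_\nu\theta=0$ on $\dO$,
\[
\Psi_1=O_{C^\infty}(D^2)+\phi(w+X)+\phi(w+Y)-2\iota\phi(w).
\]
The function $\psi$ is $C^\infty$-close to $\omega\cdot\nabla_{x'}\theta(\bar z,\eta)$, where $\omega=(x'-y')/\ell$. Moreover, $\eta'\mapsto\nabla_{x'}\theta(\bar z,0,\eta')$ parametrizes the unit sphere near $\bar\xi$. Call the pair \emph{aligned} if $\omega$ is close to $\pm\bar\xi$. In that case $|\partial_w\psi|\sim1$, and $\psi$ has a nondegenerate critical point in $\eta'$. Otherwise $|\nabla_{\eta'}\psi|\sim1$ on the support of $c$, once this support is small.

Decompose $c$ dyadically in $\pm w$, with a central piece $|w|\le2\lambda^{-2/3}$. Regard $\mu$ as constant on each piece, and put $\bar\mu=\mu+\sqrt D\ll1$. On the pieces contained in $w\ge\lambda^{-2/3}$, which we call \emph{hyperbolic}, define
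\[
T=\bar\mu,\quad M=\frac1{\min\{\mu_x,\mu_y\}}\quad(\iota=0);\qquad T=\frac D{\bar\mu},\quad M=\frac D{\mu\bar\mu^2}\quad(\iota=1).
\]
Differentiate $\Psi_1$, using $\phi(w+X)-\phi(w)=X\int_0^1(w+sX)^{1/2}ds$ when $\iota=1$. This gives
\begin{gather}
\Psi_1\in S(\bar\mu^2T),\qquad\partial_w\Psi_1\in S(T),\qquad\partial_w\Psi_1\sim T,\label{ph1}\\
\partial_w^2\Psi_1\in S(M),\qquad(-1)^\iota\partial_w^2\Psi_1\sim M,\qquad T\lesssim\mu_x\mu_yM .\label{ph2}
\end{gather}

On the other pieces we move $e^{-2i\iota k\phi(w)}$ into the amplitude. We do the same with $e^{ik\phi(w+X)}$ if $x_d\le C_1\mu^2$, where $C_1$ is large, and likewise for $y$. This is legitimate: $\phi(w+X)$ vanishes unless $\mu\sim\lambda^{-1/3}$ or $x_d\gtrsim\mu^2$, and then $\cE_D^N$ absorbs the resulting powers of $\lambda\mu^3$. If $D\le C_1\mu^2$, the term $O(D^2)$ is absorbed too, and we put $T=0$. Otherwise we put $T=\bar\mu$. In both cases \eqref{ph1} holds for what is left of $\Psi_1$.

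Since $\lambda\mu^3\gtrsim1$, on all pieces
\begin{equation}\label{dom}
\lambda\bar\mu^2T\lesssim\jp{\lambda\mu^2T}^3 .
\end{equation}
Each piece has amplitude $O(\mu^{-1})$ and length $O(\mu^2)$ in $w$. Fix $C$ large, and then shrink the neighborhoods so that $\bar\mu$ is small in terms of $C$.

\smallskip\noindent\emph{(a) $T\ge C\ell$, or $T\le\ell/C$ and the pair is aligned.}
Here $|\partial_w\Psi|\sim T+\ell$. Put $P=\lambda\mu^2(T+\ell)$. If $\ell\ge C\bar\mu^2T$, then $\Psi/\ell$ is close to $\psi$ as a function of $\eta'$. We apply Lemma \ref{ibp} with the fields $\mu^2\partial_w$ and $\jp{\lambda\ell}^{-1/2}\partial_{\eta'}$. If $\ell\le C\bar\mu^2T$, we use $\mu^2\partial_w$ alone, and note that $\lambda(\ell+|\Psi|)\lesssim\jp P^3$ by \eqref{dom}. Either way the piece has norm at most
\[
\mu\jp P^{-N}\jp{\lambda\ell}^{-(n-1)/2}\lesssim\big(\mu+P^{1/2}\jp P^{-N}\big)\jp{\lambda\ell}^{-n/2}.
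\]
For each of the formulas defining $T$, the ratio $P/\mu$ is nondecreasing in $\mu$. So these bounds are summable.

\smallskip\noindent\emph{(b) $T\le C\ell$ and the pair is not aligned.}
Integration by parts in $\eta'$ gives $\mu\jp{\lambda\ell}^{-N}$, which is summable.

\smallskip\noindent\emph{(c) $\ell/C\le T\le C\ell$ and the pair is aligned.}
Here $|\Psi|\lesssim\ell$, so by \eqref{trivial} we may assume $\lambda\ell\ge1$. The hyperbolic pieces concerned fill an interval, because $T$ is monotone in $\mu$. On it, \eqref{ph2} gives $\ell/M\lesssim\bar\mu^2$ and $c\in S((M/\ell)^{1/2})$. Lemma \ref{twoscale} with $m=n-1$ then gives \eqref{goalnear} for their sum.

On a non-hyperbolic piece, $\ell\sim\bar\mu$ and $c\in S((\mu\ell)^{-1/2}(\lambda\mu^3)^{-N})$. Applying \eqref{morse} in $\eta'$ gives $(\lambda\mu^3)^{1/2-N}(\lambda\ell)^{-n/2}$, which is summable. This proves \eqref{goalnear}.

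\subsection{The case $\dist(x,\Theta)\le c_2$, $\dist(y,\Theta)\ge c_1$}
Take $L=|y|$. By Proposition \ref{far}(1), it suffices to bound \eqref{farint} in the norm $\|\cdot\|_1$. On $w\ge\lambda^{-2/3}$ this is Lemma \ref{twoscale} with $\ell=1$ and $m=2n$, taking $M=1/\mu_x$ if $\iota=0$ and $M=1/\mu$ if $\iota=1$. On each remaining piece we absorb phases as above and apply \eqref{morse} in $u$. This gives the summable bound $(\lambda\mu^3)^{1/2-N}$.

\subsection{The case $\dist(x,\Theta),\dist(y,\Theta)\ge c_2$}
Put
\[
\rho=|x|,\quad\rho'=|y|,\quad R=\rho+\rho',\quad r=\frac{\rho\rho'}R,\quad\Lambda=\frac\lambda r,\quad q=1+\frac{\lambda^{1/3}}r,\quad\Psi(z)=|x-z|+|y-z| .
\]
Note that $r\gtrsim1$. By \eqref{green} and Proposition \ref{far}(2),
\begin{equation}\label{kirch}
k^{1-n}G^s=(rR)^{-n/2}\int_{\dO}e^{ik\Psi}\beta\,a\,d\sigma(z),
\end{equation}
where $a$ is a symbol that tends to a nonzero constant as $r\to\infty$. A part of this integral gives a dispersive kernel as soon as its norm $\|\cdot\|_R$ is $O(\Lambda^{-n/2})$. This is automatic for bounded $\Lambda$.

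Let $v=-r\nabla\Psi\in\R^d$. Its derivatives in $z$ of positive order are bounded. Let $Z'=\nu\cdot\frac{x-z}{|x-z|}$, so that $v\cdot\nu=r(Z+Z')$. Let $\mathsf V$ be the tangential part of $\frac{x-z}{|x-z|}-\frac{y-z}{|y-z|}$. With $\mathrm{II}>0$ the second fundamental form, direct computation gives
\begin{gather}
\mathsf V\Psi=Z'^2-Z^2=\frac{v\cdot\nu}r\Big(\frac{v\cdot\nu}r-2Z\Big),\label{Vpsi}\\
r\operatorname{Hess}_{\dO}\Psi=A+(v\cdot\nu)\,\mathrm{II},\qquad c\min\{Z^2,Z'^2\}\le A\le C.\label{hess}
\end{gather}

Choose $0<\e\ll\e_1\ll1\ll C_0$. We split $1=\chi_T+\chi_P+\chi_M$, with smooth functions of $(|v|^2,v\cdot\nu,Z)$ such that:
\begin{itemize}
\item $\chi_T$ is supported in $\{|v|\le2\e,\ |Z|\le2\e_1\}$, and $\chi_P=\chi_M=0$ on $\{|v|\le\e,\ |Z|\le\e_1\}$;
\item $\chi_P$ is supported in $\{|v|\le2C_0,\ v\cdot\nu\le-\e/8\}$;
\item $\chi_M=0$ on $\{|v|\le C_0,\ v\cdot\nu\le-\e/4\}$.
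\end{itemize}

\begin{lemma}
The parts of \eqref{kirch} cut off by $\chi_M$ and $\chi_T$ are dispersive.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is large.

\emph{The part $\chi_M$.} Put $\vartheta=(1+\sup|v|)/r$. Modulo a constant, $\Psi/\vartheta$ is bounded in $C^\infty$. We claim that its Hessian is uniformly definite wherever its tangential gradient is small enough on $\operatorname{supp}\chi_M$. This follows from \eqref{hess} in each of three cases:
\begin{itemize}
\item if $|v|\ge C_0$, then $|v\cdot\nu|\sim r\vartheta$ dominates $A$;
\item if $\e\le|v|\le C_0$, then $|v\cdot\nu|\ge\e/2$, and hence $v\cdot\nu\ge\e/2$;
\item if $|v|\le\e$, then $|Z|,|Z'|\ge\e_1/2$, and $A$ dominates.
\end{itemize}
Let $h=(\lambda\vartheta)^{-1/2}\le\Lambda^{-1/2}$. If $h\le\lambda^{-1/3}$, then $\beta$ is smooth at scale $h$, and \eqref{morse} gives $O(h^n)$.

If $h>\lambda^{-1/3}$, the same argument covers $|Z|\gtrsim h$. On $|Z|\lesssim h$, both $h$ and $\vartheta$ are small. Hence $\mathsf V$ is close to twice the direction of the incident ray, and so it is transverse to the level sets of $Z$. By \eqref{Vpsi}, $|\mathsf V\Psi|\lesssim\vartheta(\vartheta+h)\ll\vartheta$. So if the gradient of $\Psi/\vartheta$ along a level set is small, its full gradient is small, and its Hessian along the level set is definite. We apply \eqref{morse} on each level set and integrate over $|Z|\lesssim h$. This gives $O(h^n)$ again.

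\emph{The part $\chi_T$.} Let $z_\perp$ be the displacement of $z$ from the line $xy$. Let $\alpha,\alpha'$ be the distances from $x,y$ to the foot of $z$ on this line. On $\operatorname{supp}\chi_T$ the foot lies between $x$ and $y$, and $|z_\perp|\sim|v|$. We have
\[
r(\Psi-|x-y|)=|\mathsf N|^2,\qquad\mathsf N=\Big(\frac r{|x-z|+\alpha}+\frac r{|y-z|+\alpha'}\Big)^{1/2}z_\perp\in\R^n .
\]
The scalar factor is comparable to $1$ and bounded in $C^\infty$. By strict convexity the support is a small patch. On it, $(\mathsf N,Z)$ is $C^\infty$-close to a configuration in which the line is tangent at some point $\bar z$.

In the tangent configuration, the kernel of $d\mathsf N(\bar z)$ is the direction of the line, which is transverse to $\{Z=0\}$. So $\mathsf N$ embeds each level set of $Z$ as a hypersurface of $\R^n$. Let $f(Z)$ be its signed distance to the origin. Strict convexity gives $|\mathsf N|\gtrsim|z-\bar z|^2$, while $|\mathsf N|\lesssim Z^2$ along a curve tangent to the line. Thus $f$ has a nondegenerate critical point, and this persists under perturbation.

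The Morse lemma with parameters now gives coordinates $(\sigma,u)$, with $\sigma$ a function of $Z$, and a small number $b$, such that
\[
|\mathsf N|^2=(\sigma^2-b)^2+|u|^2 .
\]
The origin is a critical point of $\Psi$, so $v$ is normal there and $|v|\sim|b|$. If $b\ne0$, \eqref{Vpsi} gives $|Z|\sim|b|/r$ at this point. If $b=0$, the line is tangent there and $Z=0$. Hence $Z$ vanishes at some $\sigma=O(|b|/r)$.

Put $m=(\sigma^2+|b|+\Lambda^{-1/2})^{1/2}$. Since $\lambda^{-1/3}\lesssim\Lambda^{-1/4}$, we have $|\beta|\lesssim m$. We use Lemma \ref{ibp} with the fields $\Lambda^{-1/2}\partial_u$ and $V_0=\Lambda^{-1/2}m^{-1}\partial_\sigma$. The derivatives of $\lambda\Psi$ of order at least two along these fields are bounded.

If $|b|/r\ge\lambda^{-1/3}$, then $\Lambda^{-1/2}m^{-1}\le\lambda^{-1/3}$, so $V_0^j\beta=O(m)$. If $|b|/r\le\lambda^{-1/3}$, the same holds for $|\sigma|\ge C\Lambda^{-1/4}$. In that case the region $|\sigma|\lesssim\Lambda^{-1/4}$ contributes $O(\Lambda^{-n/2})$ using the fields in $u$ alone. We are left with the bound
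\[
\Lambda^{-(n-1)/2}\int m\,\big\langle\Lambda^{1/2}\sigma(\sigma^2-b)/m\big\rangle^{-N}d\sigma .
\]
The integral is $O(\Lambda^{-1/2})$ on each of the regions $m\lesssim\Lambda^{-1/4}$, $m\sim|\sigma|$ and $m^2\sim|b|\ge2\sigma^2$. In the second region use the variable $\sigma^2$, and in the third use $|b|^{1/2}\sigma$.
\end{proof}

What remains is
\[
\cI(k,x,y)=\int_{\dO}e^{ik(\Psi-R)}\beta\,a\,\chi_P\,d\sigma(z),
\]
which vanishes unless $|\hat x+\hat y|\lesssim1/r$. Let $\cD$ stand for any of $k\partial_k$, $\rho\partial_\rho$, $\rho'\partial_{\rho'}$, $r^{-1}\partial_{\hat x}$, $r^{-1}\partial_{\hat y}$. We have $|x-z|-\rho=-\hat x\cdot z+\rho^{-1}F_0(\hat x,1/\rho,z)$ with $F_0$ smooth. Hence, for $|\hat x+\hat y|\lesssim1/r$, the functions
\begin{equation}\label{bdd}
v,\qquad r(\Psi-R),\qquad r\,\cD Z
\end{equation}
remain bounded under repeated application of $\cD$ and $\partial_z$.

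\begin{lemma}\label{concent}
For every $N$ we can write, locally in $(\rho,\rho')$, $\cI=\int e^{ik(\Psi-R)}\beta_N\,d\sigma$ with $\operatorname{supp}\beta_N\subset\operatorname{supp}\chi_P$ and
\[
|\cD^\alpha\beta_N|\lesssim q^{-N}\jp\Lambda^{-1/2}\jp{\Lambda^{1/2}Z}^{-N},\qquad|\alpha|\le N .
\]
Near $Z=0$, derivatives along the level sets of $Z$ may be included among the $\cD$. All derivatives of $\cI$ by $\lambda^{1/3}\partial_k$, $\lambda^{-2/3}\rho\partial_\rho$ and $\lambda^{-2/3}\rho'\partial_{\rho'}$ have representations of the same kind. If $r\le\lambda$, so do its derivatives by $\lambda^{-1}\partial_{\hat x}$ and $\lambda^{-1}\partial_{\hat y}$.
\end{lemma}

\begin{proof}
By \eqref{beta} and \eqref{bdd}, each $\cD$ falling on $\beta$ costs at most $q$. So for $r\ge\lambda$ there is nothing to do. Otherwise we integrate by parts with $(ik\mathsf V\Psi)^{-1}\mathsf V$, using \eqref{Vpsi} and $v\cdot\nu\sim-1$.

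Let $\lambda^{1/3}\le r\le\lambda$, so that $\Lambda^{-1/2}\ge\lambda^{-1/3}\ge1/r$. On $|Z|\le2C\Lambda^{-1/2}$ the amplitude already satisfies the bound. On $|Z|\ge C\Lambda^{-1/2}$ we have $|\mathsf V\Psi|\sim|Z|/r$, and each integration by parts gains $(\Lambda Z^2)^{-1}$.

Let $r\le\lambda^{1/3}$. On $rZ\le-\e/64$, \eqref{beta} provides arbitrary powers of $q^{-1}$ and $\jp{\lambda^{1/3}Z}^{-1}$. On $rZ\ge-\e/32$ we have $\mathsf V\Psi\sim r^{-1}(r^{-1}+|Z|)$, and each integration by parts gains
\[
\big(\Lambda(r^{-1}+|Z|)(\lambda^{-1/3}+|Z|)\big)^{-1}\lesssim q^{-2}\jp{\lambda^{1/3}Z}^{-1}.
\]
This suffices, because $\Lambda^{1/2}\sim q^{1/2}\lambda^{1/3}$.

Finally, by \eqref{bdd}, the listed derivatives of the exponential produce factors $O(q)$ that are stable under $\cD$ and $\partial_z$.
\end{proof}

In particular, $\cI$ and its $k$-derivatives are $O(\lambda^{-\infty})$ for bounded $r$. Let $r_0$ be a large constant. Let $\chi_0$ be smooth, with $\chi_0=0$ on $[0,r_0]$ and $\chi_0=1$ on $[2r_0,\infty)$. Define the \emph{Poisson term} by
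\begin{equation}\label{GP}
G^P=\chi_0(r)\,k^{n-1}(\rho\rho')^{-n/2}e^{ikR}\,\cI .
\end{equation}
We have shown that $G^s-G^P$ is dispersive in the present case. In the two preceding cases $G^P$ vanishes.

\subsection{The small frequency case}
Let $k\le2\lambda_0$ and $u_\omega=\cP_+(e^{ikz\cdot\omega}|_{\dO})$. The expansion in distorted plane waves reads
\[
\Im G=c_dk^{n-1}\int_{\Sp^n}(e^{ikx\cdot\omega}-u_\omega(x))\overline{(e^{iky\cdot\omega}-u_\omega(y))}\,d\omega .
\]
By \eqref{res} and elliptic regularity, $u_\omega$ is locally bounded under $k\partial_k$, $\partial_\omega$ and $\partial_x$. If $\psi\in C_0^\infty$ equals $1$ near $\Theta$, then $(1-\psi)u_\omega$ is the free outgoing resolvent applied to $[\Delta,\psi]u_\omega$. Hence $e^{-ik|x|}u_\omega(x)$ and its derivatives by $k\partial_k$ and $\partial_\omega$ are bounded by
\[
|x|^{2-d}\jp{k|x|}^{(d-3)/2}\lesssim\jp{k|x|}^{-n/2}.
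\]
Expand the product, and apply \eqref{morse} to the two cross terms and \eqref{trivial} to the last term. With $L=|x|+|y|$ we get
\[
\|k^{1-n}\Im(G-G_0)\|_L\lesssim\jp{\lambda|x|}^{-n/2}\jp{\lambda|y|}^{-n/2}\lesssim\jp{\lambda L}^{-n/2}.
\]
This completes the proof of Proposition \ref{structure}. \qed

\section{Proof of Theorem \ref{main}}\label{s4}

Let $U$ be $W_\lambda(t)$ or $S_\lambda(t)$. Accordingly, let $\varpi(k)=k$ or $k^2$, and $\cM=\cM_W$ or $\cM_S$. Let $U^P$ be the operator obtained from $U$ by replacing $G$ with $G^P$ in \eqref{stone}. Until Section \ref{conclusion} we assume that $\lambda\ge\lambda_0$, and that
\[
p=2\qquad\text{or}\qquad p\ge p_*=\frac{2(n+1)}{n-1}.
\]
Note that $p_*<p_d$. Put $\mathcal X=L^{p'}(\Sp^n)$ and $\mathcal Y=L^p(\Sp^n)$.

The contribution of $\overline{G^P}$ is conjugate to that of $G^P$ at time $-t$. In polar coordinates it therefore suffices to bound, from $L^{p'}(d\rho';\mathcal X)$ to $L^p(d\rho;\mathcal Y)$, the operator with kernel
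\begin{equation}\label{radial}
\int e^{i(kR-t\varpi(k))}\cA(k,\rho,\rho')\,dk,\qquad\cA=\chi(k/\lambda)\chi_0(r)\,k^n(\rho\rho')^{-n\delta}\,\cI .
\end{equation}
Here $\cI$ is viewed as an integral operator on $\Sp^n$.

\subsection{The Poisson term between two spheres}

\begin{prop}\label{angular}
For all $j,l,l',N$,
\begin{equation}\label{symbolA}
\big\|(\lambda^{1/3}\partial_k)^j(\lambda^{-2/3}\rho\partial_\rho)^l(\lambda^{-2/3}\rho'\partial_{\rho'})^{l'}\cA\big\|_{\mathcal X\to\mathcal Y}\lesssim q^{-N}\lambda^\gamma(\lambda/R)^{n\delta}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{concent}, the derivatives are handled like $\cA$ itself. Cover $\Sp^n$ by caps of radius $1/r$. Each cap in $\hat y$ interacts with boundedly many caps in $\hat x$. Since $p\ge p'$, it suffices to treat one pair of caps, near $-\omega$ and $\omega$.

Write $\hat x=(1-|\xi|^2/r^2)^{1/2}\omega+\xi/r$, with $\xi\in\omega^\perp$ bounded, and parametrize $\hat y$ by $\xi'$ in the same way. The rescaling contributes $r^{-2n/p}$ to the norm, and
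\[
\lambda^n(rR)^{-n\delta}r^{-2n/p}=(\lambda/R)^{n\delta}\Lambda^{n/2+n/p}.
\]
So we must show that, in the variables $\xi,\xi'$,
\begin{equation}\label{cap}
\|\cI\|_{L^{p'}\to L^p}\lesssim q^{-N}\lambda^\gamma\Lambda^{-n/2-n/p}.
\end{equation}
This is trivial for $\Lambda\le1$, so let $\Lambda\ge1$.

On the caps, $Z=-\nu\cdot\omega+O(1/r)$, and $\Lambda^{1/2}/r\le q^{3/2}$. Expand $\beta_N$ in a Fourier series in $(\xi,\xi')$. This reduces us to kernels
\[
\int_{\dO}e^{ik(|x-z|-\rho)}\,m(z)\,e^{ik(|y-z|-\rho')}\,d\sigma(z),\qquad|m|\lesssim q^{-N}\Lambda^{-1/2}\jp{\Lambda^{1/2}\nu\cdot\omega}^{-N},
\]
with $N$ as large as we please. For a fixed small $s_0$, the region $|\nu\cdot\omega|\ge s_0$ contributes $O(q^{-N}\Lambda^{-N/2})$. We foliate the rest by the surfaces $\Sigma_s=\{\nu\cdot\omega=s\}$, and set
\[
E_sg(\xi)=\int_{\Sigma_s}e^{ik(|x-z|-\rho)}g(z)\,dz .
\]

Modulo a function of $z$ alone, $r(|x-z|-\rho)=-\xi\cdot z+O_{C^\infty}(1/r)$. Orthogonal projection to $\omega^\perp$ maps $\Sigma_0$ diffeomorphically onto the boundary of the shadow of $\Theta$, which is a positively curved hypersurface of $\R^n$. Hence, for $r\ge r_0$ and $|s|\le s_0$, the mixed Hessian of the phase has rank $n-1$ and the Carleson--Sj\"olin curvature condition holds, uniformly in all parameters. Under these conditions the oscillatory integral theorems of H\"ormander and Stein \cite[Chapter IX, \S1]{St} give
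\[
\|E_s\|_{L^2\to L^2}\lesssim\Lambda^{-(n-1)/2},\qquad\|E_s\|_{L^2\to L^p}\lesssim\Lambda^{-n/p}\quad(p\ge p_*).
\]
The same bounds hold for the operator $E_s'$ defined with $y$.

Up to a bounded coarea factor, our operator is $\int E_s\,m\,(E_s')^{\mathsf t}\,ds$. Also $\int\sup_{\Sigma_s}|m|\,ds\lesssim q^{-N}\Lambda^{-1}$. For $p=2$ we obtain $q^{-N}\Lambda^{-n}$, which is \eqref{cap}. For $p\ge p_*$ we obtain
\[
q^{-N}\Lambda^{-1-2n/p}=q^{-N}\Lambda^{n\delta-1}\Lambda^{-n/2-n/p}.
\]
Since $1\le\Lambda\le q\lambda^{2/3}$, \eqref{cap} follows.
\end{proof}

\subsection{The wave equation}
Let $\varpi=k$. Integrating by parts in $k$, we may insert a factor $\jp{\lambda^{1/3}(R-t)}^{-N'}$ in the bounds \eqref{symbolA}. Partition $\rho$ and $\rho'$ smoothly into intervals of length $\lambda^{-1/3}$. The derivatives $\lambda^{-1/3}\partial_\rho$ and $\lambda^{-1/3}\partial_{\rho'}$ cost at most $q$. So on each pair of intervals, a Fourier expansion in $(\rho,\rho')$ reduces us to an amplitude depending only on $k$.

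The operator is then a Fourier transform, followed by a multiplier supported in $k\sim\lambda$, followed by another Fourier transform. By Lemma \ref{HY}(1) and H\"older's inequality in $k$, its norm is at most $C\lambda^{2\delta}$ times the supremum of the multiplier's norm. Summing over the intervals by Young's inequality, we get
\[
\|U^P\|_{L^{p'}\to L^p}\lesssim\lambda^{2\delta+\gamma}\sup_{R\ge r_0}\,(\lambda/R)^{n\delta}\,(1+\lambda^{1/3}/R)^{-N}\jp{\lambda^{1/3}(R-|t|)}^{2-N'}.
\]
If $R\sim|t|$, this is bounded by the right side of \eqref{mainW}. Otherwise the last factor is $O((\lambda^{1/3}\jp t)^{2-N'})$, and the same conclusion holds.

\subsection{The Schr\"odinger equation}
Let $\varpi=k^2$. Unless $t>0$ and $R\sim\lambda t$, we have $|R-2tk|\gtrsim R+\lambda|t|$. Integration by parts then bounds \eqref{radial} by
\begin{equation}\label{tail}
C_N\big(\lambda^{1/3}(R+\lambda|t|)\big)^{-N},
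\end{equation}
which is more than enough. So we localize smoothly to $R\sim\lambda t$. There \eqref{radial} equals
\begin{equation}\label{chirp}
t^{-1/2}e^{iR^2/4t}\,\cB(\rho,\rho'),\qquad\cB=\int e^{-iu^2}\cA\Big(\frac R{2t}+\frac u{\sqrt t},\rho,\rho'\Big)\,du .
\end{equation}
We have $t^{-1/2}\lesssim q^{1/2}\lambda^{1/3}$ and $\lambda^{-2/3}R/t\lesssim\lambda^{1/3}$. Integrating by parts for $|u|\ge1$, we see that $\cB$ satisfies the bounds \eqref{symbolA} in $\rho$ and $\rho'$.

By a further smooth partition, and symmetry of these bounds, assume $\rho\gtrsim\rho'$. Put $\rho=\lambda^{1/3}ts$ and $\rho'=2\lambda^{-1/3}s'$. The derivatives in $s,s'$ cost at most $q$, and the phase is $ss'$ plus functions of one variable. Lemma \ref{HY}(2) gives the norm bound
\[
t^{-1/2}\,t^{1/p}\,\lambda^\gamma t^{-n\delta}\sup q^{-N}\lesssim t^{-d\delta}\lambda^\gamma\min\{1,t\lambda^{2/3}\}^N .
\]
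So $U^P$ satisfies \eqref{mainS}.

\subsection{End of the proof}\label{conclusion}
The case $p=2$ above shows that $U^P$, and hence $U+U^P$, is uniformly bounded on $L^2$. By Proposition \ref{structure} and Lemma \ref{disp}, the kernel of $U+U^P$ is $O(\cM)$. Interpolation gives, for all $\lambda>0$,
\begin{equation}\label{regular}
\|U+U^P\|_{L^{p'}\to L^p}\lesssim\cM^{2\delta},\qquad2\le p\le\infty .
\end{equation}
This proves \eqref{mainW} and \eqref{mainS} for $p=2$ and $p\ge p_*$. The range in between follows by interpolation, since $\gamma(p_*)=0$.

For $p<\infty$, \eqref{mainfull} follows from \eqref{mainS}, the Littlewood--Paley square function estimate for $H$ (see \cite{KVZ}), and Minkowski's inequality. If $d=3$ and $p=\infty$, we sum the kernels over dyadic $\lambda$. The sum for $U+U^P$ is $O(\cM_S)$ by Lemma \ref{disp}. For $U^P$, at given $(x,y,t)$ only boundedly many $\lambda$ satisfy $R\sim\lambda|t|$, and the others are summed by \eqref{tail}. \qed

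\section{Proofs of Theorems \ref{sharp} and \ref{generic}}\label{s5}

\subsection{Proof of Theorem \ref{sharp}}
By \eqref{regular} it suffices to bound $U^P$ from below. As in \cite{IL,Iv}, we put the two points on an axis of the ball: $x=\rho\omega$ and $y=-\rho'\omega$. We take $r=A\lambda^{1/3}$, with $A$ a large constant.

The phase depends only on $z\cdot\omega$, and $r\Psi''=-1+O(1/r)$. It attains its maximum $\Psi_0=R+O(1/r)$ where $z\cdot\omega=O(1/r)$. Also $Z=-z\cdot\omega+O(1/r)$ and $v=-z+(z\cdot\omega)\omega+O(1/r)$. So $\chi_P=1$ near the equator and $\chi_P=0$ near the poles. Define $s$ by $\Psi=\Psi_0-s^2/(2\lambda)$, with $s$ increasing in $Z$. Then, with $\kappa=k/\lambda$,
\[
e^{ikR}\cI=\Lambda^{-1}e^{ik\Psi_0}b(\kappa),\qquad b(\kappa)=\int e^{-i\kappa s^2/2}f(\kappa,s)\,ds .
\]

By Proposition \ref{far}(2), $f$ and its $\kappa$-derivatives are uniformly $O(\jp s)$, and they are uniformly symbols of order one in $|s|\ge1$. Since $\Lambda^{1/2}\lambda^{-1/3}=A^{-1/2}$, we also have $f\to c\,s_+$ pointwise as $A,\Lambda\to\infty$, with $c\ne0$. Hence $b$ is bounded in $C^\infty$ and tends to $c/(i\kappa)$. Fix $A$ so that $|i\kappa b-c|\le|c|/2$ for large $\lambda$. Now $\Lambda\sim\lambda^{2/3}$.

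For $t$ as in the theorem, we can choose $\rho,\rho'$ with this value of $r$ so that $\Psi_0=t$ for waves, or $\Psi_0=2\lambda t$ for Schr\"odinger. The term $\overline{G^P}$ is non-stationary in $k$. For the term $G^P$, the integral in $k$ does not oscillate in the first case, and has a nondegenerate critical point at $k=\lambda$ in the second. In both cases
\[
|U^P(x,y)|\gtrsim\cM\Lambda^{n/2-1}.
\]
This matches the upper bound for $p=\infty$ from Section \ref{s4}.

Take polar boxes $B\ni x$ and $B'\ni y$ of angular radius $\e/\lambda$. Their radial lengths are $\e/\lambda$ for waves, and $\e\lambda^{-2/3}\rho$, $\e\lambda^{-2/3}\rho'$ for Schr\"odinger. By Lemma \ref{concent}, \eqref{radial} and \eqref{chirp}, the kernel varies on $B\times B'$ by $O(\e)\cM\Lambda^{n/2-1}$. For Schr\"odinger this holds after removing the factor $e^{iR^2/4t}$. Up to an error $O(\e^2)$, that factor is a product of unimodular functions of $\rho$ and of $\rho'$, because the product of the radial lengths is $O(\e^2t)$.

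Fix $\e$ small. In both cases $|B||B'|\sim\cM^{-2}\Lambda^{-n}$. Testing on modulated indicator functions of the boxes gives
\[
\|U^P\|_{L^{p'}\to L^p}\gtrsim\cM\Lambda^{n/2-1}(|B||B'|)^{1/p}\sim\cM^{2\delta}\Lambda^{n\delta-1}\sim\lambda^\gamma\cM^{2\delta}.
\]
The last assertion follows by letting $\lambda\to\infty$ at fixed $t$, since $\chi(\sqrt H/\lambda)$ is uniformly bounded on $L^p$ by the Gaussian heat kernel bound. \qed

\subsection{Proof of Theorem \ref{generic}}
Let $d=4$. For $\omega\in\Sp^3$, let $O_\omega\subset\omega^\perp$ be the boundary of the orthogonal projection of $\Theta$. Consider the following condition.

\begin{quote}
(G) For all $\omega$ and all $\xi\in\omega^\perp$, every critical point of $|\cdot-\xi|^2$ on $O_\omega$ with zero Hessian has Milnor number at most $7$.
\end{quote}

We use the classification of germs in two variables with zero $2$-jet \cite{AGV}. Those with Milnor number at most $7$ are simple, of type $D_4,\dots,D_7$, $E_6$ or $E_7$. The others are determined by a closed algebraic condition of codimension $4$ on the $8$-jet.

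\emph{Condition (G) is open and dense.} Write $\partial\Theta$ near a point as a graph $z_4=f(z_1,u)$, $u\in\R^2$, over its tangent plane, with $\omega$ along $z_1$. Then $O_\omega$ is the graph of $g(u)=\min_{z_1}f(z_1,u)$. The map from jets of $f$ to jets of $g$ is a submersion, as one sees by adding functions of $u$ to $f$.

A critical point with zero Hessian requires $g''(0)=c\,\mathrm{Id}$ for some $c>0$, which is two conditions, and $\xi$ must be the center of curvature. The germ is then $|u|^2+g^2-2g/c$. Its Taylor coefficients of order at least $3$ correspond to those of $g$ by a triangular diffeomorphism. So (G) fails in codimension $2+4=6$ for a given $\omega$.

The unit tangent vector $\omega$ ranges over a $2$-sphere. Hence the $8$-jets of hypersurfaces at which (G) fails form a closed semialgebraic set of codimension at least $4$. Since $\dim\partial\Theta=3$, Thom's transversality theorem shows that (G) is dense. It is open by compactness.

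\emph{Condition (G) implies the estimates.} Put $\hat y=-\omega$ and parametrize $\hat x$ by $\xi$ as in Proposition \ref{angular}. The restriction of $r(\Psi-R)$ to the surface $\{Z=s\}$ depends smoothly on $(\omega,\xi,r/\rho,1/r,s)$. At $1/r=s=0$ it is the function $\frac12|\cdot-\xi|^2$ on $O_\omega$, up to a constant.

For $1/r$ and $s$ small, the oscillatory integrals over these surfaces with large parameter $\Lambda$ are therefore uniformly $O(\Lambda^{-1/2})$. Where the gradient or the Hessian is nonzero, this is van der Corput's lemma. At the other points we use Duistermaat's theorem \cite[\S4.3]{Du}: for any smooth unfolding of a simple singularity in $m$ variables, the integral is uniformly $O(\Lambda^{-(m-1)/2-\e})$ for some $\e>0$.

Taking $r_0$ large and integrating in $s$, Lemma \ref{concent} now gives $|\cI|\lesssim q^{-N}\jp\Lambda^{-3/2}$, and the same for its derivatives. This is \eqref{cap} for $p=\infty$ without the factor $\lambda^\gamma$. The rest of Section \ref{s4}, including the summation over $\lambda$, applies with $\gamma=0$. \qed

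\section{Appendix}

\subsection{Airy functions}\label{airy}
Let $A_\pm=\frac12(\Ai\mp i\operatorname{Bi})$, so that $\Ai=A_++A_-$. On $\R$ these functions are conjugate and do not vanish, and their Wronskians with $\Ai$ are nonzero constants. As $s\to+\infty$, the functions
\[
e^{\mp\frac23is^{3/2}}A_\pm(-s),\qquad e^{-\frac23s^{3/2}}A_\pm(s),\qquad e^{\frac23s^{3/2}}\Ai(s)
\]
are elliptic symbols of order $-\frac14$. By \cite[Section 9]{MT85},
\begin{equation}\label{fock}
\frac1{A_+(s)}=\int e^{i(\sigma s+\sigma^3/3)}\,\mathsf F(\sigma)\,d\sigma,
\end{equation}
where $\mathsf F$ is a classical symbol of order one that decreases rapidly, with all its derivatives, as $\sigma\to-\infty$.

\subsection{Oscillatory integrals}

\begin{lemma}\label{ibp}
Let $V_j=h_j(u_j)\partial_{u_j}$ be vector fields in some of the variables, with $V_j^lh_j'$ bounded for all $l\ge0$. Let $\Psi$ be real and independent of $k$, and put $\mathcal N=(1+\sum|\lambda V_j\Psi|^2)^{1/2}$. Suppose that, on the compact support of $c$, we have $|\lambda V^\alpha\Psi|\lesssim\mathcal N$ for $|\alpha|\ge1$ and $|V^\alpha(k\partial_k)^lc|\lesssim B(u)$ for all $\alpha,l$. Then, for every $N$,
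\[
\Big\|\int e^{ik\Psi}c\,du\Big\|_L\lesssim\int_{\operatorname{supp}c}B\,\mathcal N^{-N}\big(1+\lambda|\Psi|/\jp{\lambda L}\big)^d\,du .
\]
\end{lemma}

\begin{proof}
The operator $\mathcal N^{-2}\big(1-i(\lambda/k)\sum(\lambda V_j\Psi)V_j\big)$ fixes $e^{ik\Psi}$. The coefficients of its transpose are $O(\mathcal N^{-1})$ with all their derivatives by $V_j$ and $k\partial_k$. Integrate by parts $N$ times, and apply \eqref{trivial} under the integral sign.
\end{proof}

Here is a special case. Let $u\in\R^m$ be bounded, $|\Psi|\lesssim L$, and $\Psi=\text{const}+\vartheta\psi$. Suppose that $\psi$ is bounded in $C^\infty$ and $|\nabla\psi|+|\det\psi''|\gtrsim1$ on $\operatorname{supp}c$. Put $h=\jp{\lambda\vartheta}^{-1/2}$, and suppose that $c$ stays $O(B)$ under $h\partial_u$ and $k\partial_k$. The part of the support where $|\nabla\psi|\le s$ has measure $O(s^m)$. Therefore
\begin{equation}\label{morse}
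\Big\|\int e^{ik\Psi}c\,du\Big\|_L\lesssim Bh^m .
\end{equation}

\begin{lemma}\label{twoscale}
Let $0<\ell\le1$. Let $w$ range over a subinterval of $[\lambda^{-2/3},1]$ and $u$ over a fixed ball of $\R^m$. Let $M(w)>0$ satisfy $M(w)\sim M(w')$ for $w\sim w'$, with $w^{3/2}M$ comparable to a nondecreasing function. Suppose that
\[
\Psi,\ \partial_w\Psi\in S(\ell),\qquad\partial_w^2\Psi\in S(M),\qquad|\partial_w^2\Psi|\sim M,\qquad|\nabla_u\Psi|\sim\ell\,|u-u_c(w)|,\qquad|u_c'|\lesssim1 .
\]
Suppose also that $\ell/M$ is small enough in terms of these constants. Then, for compactly supported $c\in S(M^{1/2})$,
\[
\Big\|\iint e^{ik\Psi}c\,dw\,du\Big\|_\ell\lesssim\lambda^{-1/2}\jp{\lambda\ell}^{-m/2}.
\]
\end{lemma}

\begin{proof}
The function $g(w)=\partial_w\Psi(w,u_c(w))$ satisfies $|g'|\sim M$, so it is monotone. On a dyadic piece $w\sim\mu^2$, put
\[
P=\lambda M\mu^4,\qquad h_0=\min\{\mu^2,(\lambda M)^{-1/2}\},\qquad h=\jp{\lambda\ell}^{-1/2}\gtrsim h_0 .
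\]
Use Lemma \ref{ibp} with the fields $h_0\partial_w$ and $h\partial_u$. The derivatives of $\lambda\Psi$ of order at least two along them are bounded. Since $|\partial_w\Psi-g|\lesssim\ell|u-u_c|$,
\[
\mathcal N\gtrsim\jp{\lambda h_0g}+\jp{\lambda h\ell|u-u_c|}.
\]
So the piece has norm at most $h^mM^{1/2}\int_{w\sim\mu^2}\jp{\lambda h_0g}^{-N}dw$. This is always $O(h^m\lambda^{-1/2})$.

Except on boundedly many pieces around the minimum of $|g|$, monotonicity gives $|g|\gtrsim M\mu^2$. The bound then improves by the factor $P^{1/2}\jp P^{-N/2}$. These factors are summable, because $P/\mu$ is comparable to a nondecreasing function.
\end{proof}

\subsection{A Hausdorff--Young inequality with operator-valued amplitude}

\begin{lemma}\label{HY}
Let $2\le p\le\infty$, $\mathcal X=L^{p'}(\Sp^n)$ and $\mathcal Y=L^p(\Sp^n)$.

(1) The Hausdorff--Young inequality from $L^{p'}$ to $L^p$ holds on $\R$, $\mathbb Z$ and the circle for functions with values in $\mathcal X$ or in $\mathcal Y$.

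(2) If $\cB(s,s'):\mathcal X\to\mathcal Y$ is bounded with all its derivatives, then $f\mapsto\int e^{iss'}\cB(s,s')f(s')\,ds'$ is bounded from $L^{p'}(\R;\mathcal X)$ to $L^p(\R;\mathcal Y)$.
\end{lemma}

\begin{proof}
Part (1) follows from the scalar inequality and Minkowski's inequality.

For (2), localize smoothly to $|s-l|\le1$ and $|s'-j|\le1$, with $l,j\in\mathbb Z$. Write $ss'=(s-l)(s'-j)+js+ls'-lj$. Absorb the first term into the amplitude, and expand the amplitude in a Fourier series. This reduces us to the operator whose value on $|s-l|\le1$ is
\[
\sum_je^{ijs}\,\cB_{lj}\,\hat f_j(l),\qquad\hat f_j(l)=\int_{|s'-j|\le1}e^{ils'}f(s')\,ds',\qquad\|\cB_{lj}\|\lesssim1 .
\]
By (1), Minkowski's inequality, and (1) again, its output has norm at most
\[
\|\hat f_j(l)\|_{\ell^p_l\ell^{p'}_j\mathcal X}\le\|\hat f_j(l)\|_{\ell^{p'}_j\ell^p_l\mathcal X}\lesssim\|f\|_{L^{p'}(\R;\mathcal X)}.\qedhere
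\]
\end{proof}

\end{document}
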